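\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\cB}{\mathcal B}
\newcommand{\cS}{\mathcal S}
\newcommand{\cW}{\mathcal W}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\FF}{\mathbb F}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\RR}{\mathbb R}
\newcommand{\dist}{\operatorname{dist}}

\title{Commensurated subgroups of lattices in affine buildings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Suppose that a group $\Gamma$ acts properly and cocompactly on a building of type $\widetilde A_2$, classical or exotic. We show that every commensurated subgroup of $\Gamma$ is finite or of finite index. We prove the same for cocompact lattices in split simple groups of rank at least two over $p$-adic fields, and in $\mathrm{PGL}_n$, $n\ge 3$, over any non-archimedean local field. This settles the Margulis--Zimmer conjecture for these lattices. The proof counts cosets along walls, and rests on a sharp quantitative form of the irreducibility of the subshift of strips.
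\end{abstract}

\maketitle

\section{Introduction}

Fix a thick, locally finite building $\cB$ of type $\widetilde A_2$, with vertex set $V$ and type function $\tau:V\to\ZZ/3\ZZ$. The neighbours of a vertex $v$ form a projective plane, whose order $q\ge2$ does not depend on $v$. The neighbours of type $\tau(v)+1$ will be called the \emph{points at} $v$, and the others the \emph{lines at} $v$. Groups acting properly and cocompactly on such buildings include the cocompact lattices of $\mathrm{PGL}_3$ over a non-archimedean local field, and also many groups whose buildings are \emph{exotic}, that is, not of algebraic origin \cite{cmsz,bcl}.

A \emph{wall segment} is a path $v_0,v_1,\dots,v_n$ in which each $v_{i+1}$ is a point at $v_i$ not lying on the line $v_{i-1}$. Infinite wall segments are \emph{rays}, and $\Omega$ denotes the set of parallel classes of rays. These are the points of the projective plane at infinity. Given $\xi\in\Omega$, exactly one ray in the class $\xi$ starts at $v$, and we write $v^+$ for its next vertex. If $\ell$ is a line at $v$ through $v^+$, we call $v\to\ell$ a \emph{side step}. Every edge lies in an apartment having $\xi$ in its boundary, and inspection of such apartments gives the following facts.

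(a) The vertices $w$ with $w^+=v$ are the $q^2$ lines at $v$ which miss $v^+$.

(b) The vertices $y$ with a side step $y\to v$ are the $q^2+q$ points at $v$ other than $v^+$. For such $y$, the vertex $y^+$ is the line at $v$ joining $y$ to $v^+$.

(c) If $v\to\ell$ is a side step, then so are $\ell\to v^+$ and $v^+\to\ell^+$. The map $\ell\mapsto\ell^+$ is a perspectivity in the plane at $v^+$, hence a bijection from the side steps out of $v$ to those out of $v^+$.

A side step therefore generates a \emph{strip} $x_0=v$, $x_1=\ell$, $x_{i+2}=x_i^+$, as in Figure \ref{strip}. Strips are exactly the sequences in which $x_{i+1}$ is a line at $x_i$, any three consecutive terms span a triangle, and $x_{i+3}\ne x_i$.

\begin{figure}[htbp]
\begin{verbatim}
                  x1 ----- x3 ----- x5 -- ...
                 /  \     /  \     /  \
               x0 ----- x2 ----- x4 ----- ...
\end{verbatim}
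\caption{A strip heading towards $\xi$.}\label{strip}
\end{figure}

When $\Gamma$ is type rotating and simply transitive on $V$, Robertson and Steger \cite{rs} proved that strips modulo $\Gamma$ form an irreducible subshift. Their argument has two parts. The transport of triangles along a wall is bijective, so that certain counts do not depend on position. A count of punctured lines in a projective plane then forces irreducibility. We shall use the same two ideas to study the subgroups of $\Gamma$.

A subgroup $\Lambda$ of a group $\Gamma$ is \emph{commensurated} if $\Lambda\cap\gamma\Lambda\gamma^{-1}$ has finite index in $\Lambda$ for every $\gamma\in\Gamma$. Normal subgroups, finite subgroups and subgroups of finite index all have this property.

\begin{example}
The group $\mathrm{SL}_3(\ZZ[1/p])$ commensurates $\mathrm{SL}_3(\ZZ)$, which is infinite and of infinite index. Here the larger group is a lattice in a product of two simple groups. By contrast, if $n\ge5$ and $p\equiv1 \pmod 4$, then $\mathrm{SO}_n(\ZZ[1/p])$ is a cocompact lattice in the single split group $\mathrm{SO}_n(\mathbb Q_p)$, and $\mathrm{SO}_n(\ZZ)$ is finite.
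\end{example}

In the late 1970s Margulis and Zimmer conjectured that every infinite commensurated subgroup of an $S$-arithmetic group of rank at least two is $S'$-arithmetic for some $S'\subseteq S$; see \cite{sw}. For a lattice in a single simple group, this says that commensurated subgroups are finite or of finite index, which strengthens the Normal Subgroup Theorem of Margulis \cite{mar}. Venkataramana \cite{ven} proved the conjecture for arithmetic groups of $\mathbb Q$-rank at least two. Shalom and Willis \cite{sw} treated Chevalley groups over number fields, apart from some cases of $\mathrm{SL}_2$, using bounded generation by unipotent elements. Shalom, Venkataramana and Willis \cite{svw} have recently proved it for all non-uniform irreducible lattices in real semisimple groups of higher rank. Its relation to a question of Greenberg and Shalom is discussed in \cite{bfml}. For exotic buildings, the Normal Subgroup Theorem itself is recent \cite{bfl,lw}. We know of no earlier proof of the conjecture for any of the lattices treated here.

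\begin{remark}
The method of \cite{sw} shows that the image of $\Gamma$ in any totally disconnected locally compact group normalizes a compact open subgroup. This is false for a lattice in a $p$-adic group, as the inclusion map shows. We must therefore allow the indices of intersections of conjugate subgroups to grow exponentially, and draw a conclusion from that growth.
\end{remark}

Our results are as follows.

\begin{theorem}\label{main}
Let $\Gamma$ act properly and cocompactly on a thick, locally finite building of type $\widetilde A_2$. Then every commensurated subgroup of $\Gamma$ is finite or of finite index.
\end{theorem}

\begin{theorem}\label{split}
Let $\FF$ be a non-archimedean local field, and let $\mathbf G$ be a connected, split, almost simple $\FF$-group of rank at least two. If $\FF$ has characteristic $2$, assume that $\mathbf G$ is of type $A_n$. Then every commensurated subgroup of a cocompact lattice in $\mathbf G(\FF)$ is finite or of finite index.
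\end{theorem}

The indices mentioned above grow at some exponential rate $h$ along a typical wall. If $h=0$, property (T) applies. If $h>0$, the two ideas of \cite{rs} give two commuting operators and a sharp norm estimate for one of them. These produce almost $\Lambda$-invariant probability measures on $\Omega$, which force $\Lambda$ to be finite.

Several other ingredients have precedents. Passing to a locally compact completion was proposed by Margulis and Zimmer \cite{sw}. The subgroups $N_\xi$ below are modelled on the subgroups in Willis's structure theory \cite{wi}. The solution of a cocycle equation by a commuting operator with spectral gap follows Shalom \cite{sh}. Dynamics along walls is central in \cite{bcl,bfl,lw}. Proposition \ref{gap} is a building analogue of Howe's estimate for $\mathrm{SL}_2\ltimes\FF^2$ \cite{ht}.

Section 2 contains the proof of Theorem \ref{main}, and Section 3 adapts it to prove Theorem \ref{split}.

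\section{Proof of the conjecture for $\widetilde A_2$ buildings}

In both theorems $\Gamma$ acts properly and cocompactly on an affine building, and the following results are available.
\begin{itemize}
\item[(T)] $\Gamma$ has Kazhdan's property (T) \cite[\S\S1.6, 1.7, 5.7]{bhv}.
\item[(N)] Every normal subgroup of $\Gamma$ is finite or of finite index \cite{mar,bfl,lw}.
\item[(F)] Every finitely generated subgroup of $\Gamma$ is virtually solvable or contains a nonabelian free group \cite{ti,op}.
\end{itemize}
It suffices to prove the theorems for a subgroup of finite index, so we assume that $\Gamma$ preserves types. The first three lemmas will be used again in Section 3. For them, $V$ may be any $\Gamma$-invariant set of vertices of the building, made into a connected regular locally finite $\Gamma$-graph.

Fix a commensurated subgroup $\Lambda$. Let $H$ be the closure of the image of $\Gamma$ in $\mathrm{Sym}(\Gamma/\Lambda)$. This group is locally compact, and the closure $U$ of the image of $\Lambda$ is a compact open subgroup with preimage $\Lambda$ \cite[\S3]{sw}. We use the same letter for an element of $\Gamma$ and its image. By (T), conjugation by $\Gamma$ preserves Haar measure on $H$.

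For one vertex $v$ in each orbit put $U_v=\bigcap_{\gamma\in\Gamma_v}\gamma U\gamma^{-1}$, and extend by $U_{\gamma v}=\gamma U_v\gamma^{-1}$. Fix a vertex $o$, and let $\Lambda_o$ be the preimage of $U_o$ in $\Gamma$. Then $\Lambda_o$ is commensurable with $\Lambda$, and
\begin{equation}\label{short}
U_{\lambda o}=U_o\qquad(\lambda\in\Lambda_o).
\end{equation}

For a compact subgroup $Q$ and an open subgroup $O$ of $H$, put
$$\delta(Q,O)=\log\,[Q:Q\cap O].$$
The index is the number of left cosets of $O$ which meet $Q$. So $\delta(Q,O)$ increases with $Q$. It is continuous under decreasing intersections of the groups $Q$, and under closures of increasing unions inside a compact group. Also
\begin{equation}\label{chain}
\delta(Q,O\cap O')=\delta(Q,O)+\delta(Q\cap O,O').
\end{equation}
The function $d(v,w)=\delta(U_v,U_w)$ is $\Gamma$-invariant and satisfies the triangle inequality. Hence it is at most a constant times $\dist(v,w)$. The difference $d(v,w)-d(w,v)$ is the logarithm of a ratio of Haar measures, and is bounded.

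We begin with two conditions, either of which gives the desired conclusion.

\begin{lemma}\label{slow}
Let $(Z_n)$ be the lazy simple random walk on $V$. If the mean of $d(Z_0,Z_n)$ is $o(n)$ for every starting vertex, then $\Lambda$ is finite or of finite index.
\end{lemma}

\begin{proof}
Let $\pi$ be the unitary representation of $\Gamma$ on $L^2(H)$ by conjugation. The equivariant maps $F:V\to L^2(H)$ form a Hilbert space, with $\|F\|^2=\sum_{v\in\Gamma\backslash V}|\Gamma_v|^{-1}\|F(v)\|^2$. The walk acts on it as a positive contraction $M$. Let $F_0(v)$ be the normalized indicator function of $U_v$. Then
$$\langle F_0(v),F_0(w)\rangle=e^{-(d(v,w)+d(w,v))/2},$$
so Jensen's inequality gives $\langle M^nF_0,F_0\rangle\ge e^{-o(n)}$. Thus $1$ is in the spectrum of $M$. This gives unit vectors $F$ which vary arbitrarily little along edges, so $\pi$ has almost invariant vectors. By (T) it has a nonzero invariant vector.

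Approximating that vector, we find $f\in C_c(H)$ and $c>0$ with $|\langle\pi(\gamma)f,f\rangle|\ge c$ for all $\gamma$. Cover the support of $f$ by $j$ left cosets of $U$. The common support of $f$ and $\pi(\gamma)f$ then lies in $j^2$ cosets of $U\cap\gamma U\gamma^{-1}$. Hence the indices
$$[\Lambda:\Lambda\cap\gamma\Lambda\gamma^{-1}]=[U:U\cap\gamma U\gamma^{-1}]$$
are bounded. By the theorem of Schlichting and Bergman--Lenstra \cite{sch,bl}, such a subgroup $\Lambda$ is commensurable with a normal subgroup. Now apply (N).
\end{proof}

\begin{lemma}\label{free}
If $\Lambda_o$ contains no nonabelian free group, then $\Lambda$ is finite.
\end{lemma}

\begin{proof}
By (F) and the Solvable Subgroup Theorem \cite[II.7.8]{bh}, finitely generated subgroups of $\Lambda_o$ are virtually abelian. Ascending chains of such subgroups terminate \cite[II.7.5]{bh}, so $\Lambda$ is virtually $\ZZ^r$. Suppose that $r\ge1$. A subgroup of finite index in $\Lambda$ acts cocompactly on an $r$-dimensional flat $E$. Since $\Lambda$ is commensurated, each $\gamma E$ is at finite Hausdorff distance from $E$, so $\Gamma$ preserves $\partial E$.

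As $E$ lies in an apartment, $\partial E$ meets the interiors of only finitely many simplices at infinity. A subgroup $\Gamma'$ of finite index therefore fixes a vertex at infinity. By (T), $\Gamma'$ preserves the associated Busemann function. This function is unbounded, which contradicts cocompactness.
\end{proof}

The next step is to replace the subadditive function $d$ by an additive one with the same growth. For a closed subgroup $Q\le H$ and compact open subgroups $O,O'$, put
$$b_Q(O,O')=\delta(Q\cap O',O)-\delta(Q\cap O,O').$$
This is the logarithm of the ratio of the Haar measures of $Q\cap O'$ and $Q\cap O$ in $Q$. Writing $b_Q(v,w)=b_Q(U_v,U_w)$, we have
\begin{equation}\label{bd}
b_Q(u,v)+b_Q(v,w)=b_Q(u,w),\qquad -d(v,w)\le b_Q(v,w)\le d(w,v).
\end{equation}

Let $U^r_v$ be the intersection of the $U_w$ with $\dist(v,w)\le r$. Given a sequence of vertices $(v_n)$, define
$$Q^r=\overline{\bigcup_j\ \bigcap_{n\ge j}U^r_{v_n}}\ ,\qquad N=\bigcap_r Q^r.$$
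The closed subgroup $N$ depends equivariantly on the sequence. It does not change when the sequence is shifted or is moved a bounded distance. The numbers $b_N(v,w)$ are measurable functions of the sequence, since each of their two terms is an iterated monotone limit of functions of finitely many $v_n$.

\begin{lemma}\label{stable}
Let $(v_n)_{n\ge0}$ be a random sequence of vertices, defined up to the action of $\Gamma$, with bounded steps and shift invariant law. Let $h=\lim\frac1n\EE\, d(v_n,v_0)$. Then $\EE\, b_N(v_0,v_1)=h$.
\end{lemma}

\begin{proof}
Fix $r$, and write $Q=Q^r$, $O_n=U^r_{v_n}$ and $O_I=\bigcap_{n\in I}O_n$. Put $D(n)=\EE\,\delta(O_n,O_0)$. Since $[U_v:U_v^r]$ is bounded, $D(n)/n\to h$. We estimate the two terms of $b_Q(O_0,O_n)$.

By \eqref{chain} and monotonicity,
$$\delta(O_n,O_0)-\delta(O_{[n,\infty)},O_0)\le\delta(O_n,O_{[0,n)})-\delta(O_{[n,\infty)},O_{[0,n)}).$$
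The numbers $\epsilon_i=\EE\,\delta(O_{[1,i]},O_0)$ decrease to $\epsilon_\infty=\EE\,\delta(O_{[1,\infty)},O_0)$. By \eqref{chain} and stationarity, the right side above has mean $\sum_{i=1}^n(\epsilon_i-\epsilon_\infty)=o(n)$. Since $Q\cap O_n\supseteq O_{[n,\infty)}$, it follows that
\begin{equation}\label{first}
\EE\,\delta(Q\cap O_n,O_0)\ge D(n)-o(n).
\end{equation}

Next, $\delta(Q\cap O_0,O_n)$ is the increasing limit of $\delta(O_0\cap O_{[j,\infty)},O_n)$ as $j\to\infty$. Expanding $\delta(O_j,O_0\cap O_n)$ by \eqref{chain} in both orders gives
$$\delta(O_0\cap O_{[j,\infty)},O_n)\le\delta(O_0\cap O_j,O_n)\le\delta(O_j,O_n)+\delta(O_n,O_0)-\delta(O_j,O_0).$$
The right side has mean $D(j-n)+D(n)-D(j)$. Telescoping shows that $\limsup_j\,(D(j)-D(j-n))\ge nh$. Therefore
\begin{equation}\label{second}
\EE\,\delta(Q\cap O_0,O_n)\le D(n)-nh.
\end{equation}

By \eqref{first} and \eqref{second}, $nh-o(n)\le\EE\, b_Q(O_0,O_n)\le D(n)$. The middle term equals $n\,\EE\, b_Q(O_0,O_1)$, so $\EE\, b_Q(O_0,O_1)=h$. Replacing $O_i$ by $U_{v_i}$ adds a bounded coboundary, so $\EE\, b_{Q^r}(v_0,v_1)=h$. Now let $r\to\infty$ and use bounded convergence.
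\end{proof}

We return to the $\widetilde A_2$ building. Let $\nu_v$ be the probability measure on $\Omega$ for which the first $n$ edges of the ray from $v$ are uniformly distributed, for every $n$. Let $\beta_\xi(v,w)$ be the Busemann cocycle, normalized so that $\beta_\xi(v,v^+)=2$. A side step then has $\beta_\xi(v,\ell)=1$. We have
\begin{equation}\label{rn}
\frac{d\nu_w}{d\nu_v}(\xi)=q^{\beta_\xi(v,w)}.
\end{equation}
Indeed, by (a) and (b) every edge is of the form $(v,v^+)$ or is a side step, in one of its orientations. The first case is immediate. In the second, fix $v$ and $\ell$. The first $n$ edges of the ray from $v$ determine $x_0,\dots,x_{2n}$. The first $n$ edges of the ray from $\ell$ determine these and also $x_{2n+1}$, for which there are $q$ choices.

All functions from now on are $\Gamma$-invariant. For a function $f$ on $V\times\Omega$ put
$$\EE f=c\sum_{v\in\Gamma\backslash V}|\Gamma_v|^{-1}\int f(v,\xi)\,d\nu_v(\xi),$$
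where $c$ is chosen so that $\EE 1=1$. Write $\PP$ and $L^2$ for the corresponding probability and Hilbert space. Interchanging $v$ and $w$ with the help of \eqref{rn} gives
\begin{equation}\label{mtp}
\EE\sum_wF(v,w,\xi)=\EE\sum_wq^{\beta_\xi(v,w)}F(w,v,\xi).
\end{equation}
Suppressing $\xi$, define operators on $L^2$ by
$$Af(v)=f(v^+),\qquad Bf(v)=\frac1{q+1}\sum_{v\to\ell}f(\ell).$$
By \eqref{mtp}, $A$ is an isometry, $A^*$ averages over the $q^2$ vertices in (a), and $B^*$ averages over the $q^2+q$ vertices in (b). The bijection in (c) shows that $A$ commutes with $B$. Each point in (b) lies on exactly $q$ of the lines in (a). Thus
\begin{equation}\label{rel}
AB=BA,\qquad B^*=A^*B.
\end{equation}
The three dimensional space of functions of $\tau(v)$ is invariant under $A$, $B$ and their adjoints. Denote its orthogonal complement by $L^2_0$.

Choosing a uniform side step out of $v$ gives a measure on the space $\cS$ of strips, and $L^2\subset L^2(\cS)$. For this measure, each $x_{i+3}$ is uniform among its $q$ possible values, given the earlier terms. Let $R$ be the operator on $L^2(\cS)$ induced by the shift $x_i\mapsto x_{i+1}$. By \eqref{mtp} and (b), $R$ is an isometry, and $R^*$ averages over the $q$ possible predecessors $x_{-1}$. On $L^2$ we have $R^2=A$. The following form of the irreducibility theorem of \cite{rs} holds for every $\Gamma$.

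\begin{lemma}\label{irred}
If $F\in L^2(\cS)$ is orthogonal to the functions of $\tau(x_0)$, then $R^{*n}F\to0$. In particular $A^{*n}\to0$ strongly on $L^2_0$, and $A$ is ergodic.
\end{lemma}

\begin{proof}
Functions of finitely many $x_i$ are dense. A power of $R^*$ maps each of them into the space of functions of $(x_0,x_1,x_2)$, which is finite dimensional and $R^*$-invariant. So it suffices to show that a nonzero eigenfunction $F$ of $R^*$ in this space, with eigenvalue of modulus one, depends only on type. Since $R$ is an isometry, $F$ is also an eigenfunction of $R$. Thus $F(x_1,x_2,x_3)=\zeta F(x_0,x_1,x_2)$ along every strip, with $|\zeta|=1$.

Each edge lies on at least three triangles. Hence two triples which differ only in the first entry have a common successor, and two which differ only in the last entry have a common predecessor. The link of $x_1$ is connected, so $F(x_0,x_1,x_2)$ depends only on $x_1$. Now $F(\ell)=\zeta F(v)$ whenever $\ell$ is a line at $v$. Going round a triangle gives $\zeta^3=1$, and connectedness of $\cB$ shows that $F$ depends only on type.
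\end{proof}

We need a quantitative version of this. Consider the wall segments $v=y_0,y_1,\dots,y_k$ with $y_1\ne v^+$. By (b) and induction, each $y_{i+1}\to y_i$ is a side step, so $\beta_\xi(v,y_k)=-k$. Let $C_kf(v)$ be the average of $f(y_k)$ over these segments.

\begin{proposition}\label{gap}
On $L^2_0$ we have $\|B\|\le 2\sqrt q/(q+1)<1$ and $\|C_k\|\le(k+1)q^{-k/2}$.
\end{proposition}

We postpone the proof and first deduce Theorem \ref{main}. Let $(v_n)$ be the ray from $v$ to $\xi$. Its law is shift invariant. Let $h$ and $N=N_\xi$ be as in Lemma \ref{stable}, and write $b_\xi=b_{N_\xi}$. The group $N_\xi$ does not depend on $v$.

Suppose first that $h=0$. Since $d\ge0$ and there are finitely many orbits of edges, the mean of $d$ over the wall segments of length $n$ with any given first edge is $o(n)$. The same holds for reversed wall segments. A vertex at vector distance $(m,n)$ from $v$ is reached in exactly one way by a wall segment of length $m$ followed, without backtracking, by a reversed wall segment of length $n$. So the mean of $d(v,\cdot)$ over this sphere is $o(m+n)$. The law of the simple random walk is constant on such spheres \cite{cm}, and Lemma \ref{slow} applies.

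From now on assume that $h>0$, and put $\eta=h/2$.

\begin{lemma}\label{cob}
There is $\psi\in L^2$ such that, for all $v,w$ and almost all $\xi$,
\begin{equation}\label{psi}
b_\xi(v,w)=\eta\,\beta_\xi(v,w)+\psi(w,\xi)-\psi(v,\xi).
\end{equation}
\end{lemma}

\begin{proof}
Let $f(v)=b_\xi(v,v^+)$, and let $g(v)$ be the average of $b_\xi(v,\ell)$ over the side steps $v\to\ell$. Both functions are bounded. Average the identity
$$b_\xi(v,v^+)+b_\xi(v^+,\ell^+)=b_\xi(v,\ell)+b_\xi(\ell,\ell^+)$$
over $\ell$, using (c). This gives $(B-1)f=(A-1)g$. Let $f_0,g_0$ be the components in $L^2_0$. By Proposition \ref{gap} we may put $\psi_0=(B-1)^{-1}g_0$, and then $f_0=(A-1)\psi_0$. By Lemma \ref{stable}, $f-f_0-h$ is a function of type with mean zero. It therefore equals $(A-1)\psi_1$ for some function of type $\psi_1$. With $\psi=\psi_0+\psi_1$, equation \eqref{psi} holds when $w=v^+$.

Let $e(v,w)$ be the difference between the two sides of \eqref{psi}. It is additive along paths, so $e(v,\ell)+e(\ell,v^+)=0$ for side steps. As an element of $L^2(\cS)$, it thus satisfies $Re=-e$. By Lemma \ref{irred}, $e$ is a function of type, so $e=R^3e=-e$. Hence $e$ vanishes on every edge, and so everywhere.
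\end{proof}

\begin{lemma}\label{tail}
If $0<s<1$, then $\EE\, q^{s\psi/\eta}<\infty$.
\end{lemma}

\begin{proof}
Let $y$ be the end of one of the segments defining $C_k$. By \eqref{psi} and \eqref{bd},
$$\psi(v)=\psi(y)-\eta k-b_\xi(v,y)\le\psi(y)-\eta k+d(v,y).$$
By the subadditive ergodic theorem, $d(v_0,v_k)/k\to2\eta$ in $L^1$. The segments defining $C_k$ make up more than half of the wall segments of length $k$ from $v$. So the mean of $d(v,y)$ over them is $2\eta k+o(k)$, uniformly in $(v,\xi)$. Since $\psi_1$ is bounded, averaging gives
$$\psi\le C_k\psi_0+\eta k+o(k).$$
Fix $\varepsilon>0$. For large $k$, Chebyshev's inequality and Proposition \ref{gap} yield
$$\PP\big(\psi>(\eta+\varepsilon)k\big)\le\PP(C_k\psi_0>1)\le(k+1)^2q^{-k}\|\psi_0\|^2.$$
Choose $\varepsilon$ with $s(\eta+\varepsilon)<\eta$ and sum over $k$.
\end{proof}

By Lemma \ref{tail}, for $0<s<1$ there is a probability measure $m_s$ on $\Omega$ proportional to $q^{s\psi(o,\cdot)/\eta}\nu_o$. Let $\lambda\in\Lambda_o$. By \eqref{short}, $b_\xi(o,\lambda o)=0$, so
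$$\psi(\lambda o,\xi)=\psi(o,\xi)-\eta\,\beta_\xi(o,\lambda o).$$
Combining this with \eqref{rn}, we obtain
$$\frac{d\lambda_*m_s}{dm_s}(\xi)=q^{(1-s)\beta_\xi(o,\lambda o)}.$$
The function $\beta_\xi(o,\lambda o)$ is bounded in $\xi$. Therefore $\|\lambda_*m_s-m_s\|\to0$ as $s\to1$.

The measure $m_s$ has no atoms. Two distinct points $\xi,\xi'\in\Omega$ determine a chamber at infinity, namely $\xi$ together with the line joining $\xi$ to $\xi'$. Pushing $m_s\times m_s$ forward gives probability measures $\widetilde m_s$ on the chambers at infinity, and these are almost $\Lambda_o$-invariant in norm.

We now use the amenability of the boundary action, as in \cite{rs96}. For a chamber at infinity $\omega$, let $\mu^n_{v,\omega}$ be the uniform measure on the $n\times n$ parallelogram of vertices at the tip of the sector from $v$ to $\omega$. If $v$ and $w$ are adjacent, the two sectors are translates in a common apartment, so $\|\mu^n_{v,\omega}-\mu^n_{w,\omega}\|=O(1/n)$. Hence the probability measures $\int\mu^n_{o,\omega}\,d\widetilde m_s(\omega)$ on $V$ become almost $\Lambda_o$-invariant as $n\to\infty$ and $s\to1$. Vertex stabilizers are finite, so $\Lambda_o$ is amenable. By Lemma \ref{free}, $\Lambda$ is finite.

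It remains to prove Proposition \ref{gap}. Let $\cW=\ker A^*$. By Lemma \ref{irred} and the Wold decomposition, $L^2_0=\bigoplus_{n\ge0}A^n\cW$. We identify this with the Hardy space of $\cW$-valued functions on the circle, so that $A$ is multiplication by $z$. The operator $B^*$ commutes with $A^*$, so it restricts to an operator $B_0$ on $\cW$. For $g\in\cW$, relation \eqref{rel} gives
$$Bg=(1-AA^*)Bg+AA^*Bg=B_0^*g+AB_0g.$$
Since $B$ commutes with $A$, it is multiplication by $z^{1/2}J(z)$, where
$$J(z)=z^{-1/2}B_0^*+z^{1/2}B_0$$
is self-adjoint. We claim that
\begin{equation}\label{claim}
\|B_0\|\le\sqrt q/(q+1).
\end{equation}
This gives $\|J(z)\|\le2\sqrt q/(q+1)$, and hence the bound for $B$.

To treat $C_k$, extend a segment $y_0,\dots,y_k$, with $k\ge1$, by a random point $y'\ne y_k^+$ at $y_k$. With probability $q/(q+1)$, the point $y'$ is off the line $y_{k-1}$ and the segment continues. Otherwise $y'$ is a line at $y_{k-1}$ which passes through $y_k$ and misses $y_{k-1}^+$. Given $y_0,\dots,y_{k-1}$, each line missing $y_{k-1}^+$ contains the same number of admissible points $y_k$. So in this case $y'$ is uniform among the vertices with $(y')^+=y_{k-1}$. Therefore
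$$C_kB^*=\frac q{q+1}\,C_{k+1}+\frac1{q+1}\,C_{k-1}A^*,\qquad C_0=1,\quad C_1=B^*.$$
It follows that $C_k^*$ is multiplication by $z^{k/2}p_k(J(z))$, where $p_0=1$, $p_1(t)=t$ and $(q+1)tp_k=qp_{k+1}+p_{k-1}$. For $t=2\sqrt q\cos\theta/(q+1)$, this recurrence has the solution
$$p_k(t)=q^{-k/2}\,\frac{q\sin(k+1)\theta-\sin(k-1)\theta}{(q+1)\sin\theta}.$$
Thus $|p_k(t)|\le(k+1)q^{-k/2}$, which is the bound for $C_k$.

Everything now depends on \eqref{claim}, and this comes from a count of punctured lines.

\begin{lemma}\label{plane}
Let $p$ be a point of a projective plane of order $q$. Let $g$ be a function with mean zero on the $q^2$ lines missing $p$. For a point $x\ne p$, let $\widehat g(x)$ be the mean of $g$ over the $q$ such lines through $x$. Then $\widehat g$ has mean zero on every line through $p$, punctured at $p$. Moreover, the mean of $|\widehat g|^2$ is $1/(q+1)$ times the mean of $|g|^2$.
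\end{lemma}

\begin{proof}
A line missing $p$ meets each punctured line exactly once, which gives the first statement. It contains $q+1$ points, and it meets any other line missing $p$ in exactly one of them. Hence
$$\sum_{x\ne p}|q\,\widehat g(x)|^2=(q+1)\sum_m|g(m)|^2+\sum_{m\ne m'}g(m)\overline{g(m')}=q\sum_m|g(m)|^2.$$
There are $q^2+q$ points $x$ and $q^2$ lines $m$, so the second statement follows.
\end{proof}

Let $g\in\cW$. For each $(u,\xi)$, the function $g(\cdot,\xi)$ has mean zero on the lines at $u$ which miss $p=u^+$. At a strip $(x_i)$, the value of $R^*g$ is $\widehat g(x_0)$, computed in the plane at $u=x_1$. Lemma \ref{plane} and \eqref{mtp} therefore give
$$R^*R^*g=0,\qquad\|R^*g\|^2=\frac{\|g\|^2}{q+1}.$$
If also $f\in\cW$, then $\|f-RR^*f\|^2=\|f\|^2-\|R^*f\|^2=\frac q{q+1}\|f\|^2$. Consequently
$$|\langle f,B_0g\rangle|=|\langle Rf,g\rangle|=|\langle f-RR^*f,R^*g\rangle|\le\frac{\sqrt q}{q+1}\|f\|\|g\|.$$
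This proves \eqref{claim}, and with it Proposition \ref{gap} and Theorem \ref{main}. \qed

\section{Proof of the conjecture for split groups}

We may assume that $\mathbf G$ is simply connected. Indeed, the image of the simply connected group is closed and normal, with abelian quotient of finite exponent \cite[I.2.3]{mar}. It therefore contains a subgroup of finite index in the finitely generated group $\Gamma$, and this subgroup lifts to a cocompact lattice with finite kernel.

Let $\mathcal O$ be the ring of integers of $\FF$, with uniformizer $\varpi$ and residue field of order $q$. Put $G=\mathbf G(\FF)$, $K=\mathbf G(\mathcal O)$, $V=G/K$ and $o=K$. Make $V$ into a connected $G$-invariant locally finite graph. Define $U_v$, $d$ and $\Lambda_o$ as before, and identify $x\in G$ with the vertex $xK$ when it occurs as an argument. Let $X=\Gamma\backslash G$, with its invariant probability measure. Let $Y$ be the cocharacter lattice of the standard split torus, and put $t_\mu=\mu(\varpi^{-1})$ for $\mu\in Y$. Each $t_\mu\ne1$ is ergodic on $X$, by the Howe--Moore theorem.

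A root $\alpha$ determines a subgroup $G_\alpha\cong\mathrm{SL}_2(\FF)$, and we put $K_\alpha=K\cap G_\alpha$. If a unitary representation of $G$ has no invariant vectors, then its restriction to $G_\alpha$ is tempered. In characteristic other than $2$, this follows from Oh's bound for matrix coefficients \cite[Theorem 1.1]{oh}, applied to a single root, together with \cite{chh}. For $\mathrm{SL}_n$ it holds in every characteristic. In that case $G_\alpha$ lies in a copy of $\mathrm{SL}_2(\FF)\ltimes\FF^2$, so by Mackey theory the restriction is induced from an amenable subgroup. Temperedness gives the following substitute for Proposition \ref{gap} \cite{chh}:
\begin{equation}\label{temp}
\text{averaging over $K_\alpha t_{\alpha^\vee}^nK_\alpha$ has norm at most $(2n+1)q^{-n}$ on $L^2_0(X)$.}
\end{equation}
Here $L^2_0(X)$ is the space of functions with mean zero.

The function $\mu\mapsto\int_Xd(x,xt_\mu)\,dx$ is subadditive, even, and invariant under the Weyl group. Hence
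$$h(\mu)=\lim_n\frac1n\int_Xd(x,xt_\mu^n)\,dx$$
extends to a Weyl invariant seminorm on $Y\otimes\RR$. If $h=0$, then the mean of $d$ over the spheres $Kt_\mu K$ is $o(|\mu|)$, and Lemma \ref{slow} applies. Otherwise $h$ is a norm, because the root system is irreducible. We assume this from now on.

Call $\mu$ \emph{generic} if it lies on exactly one wall $\ker\alpha$. For such $\mu$ put
$$\kappa(\mu)=\inf_{\varepsilon>0}\frac{h(\mu+\varepsilon\alpha^\vee)-h(\mu)}{2\varepsilon}\ \ge0.$$
Let $\mu\in Y$ be generic and dominant, so that $\alpha$ is simple, and put $a=t_\mu$. Let $P$ be the parabolic subgroup of elements $p$ for which $a^{-n}pa^n$, $n\ge0$, is bounded. Its Levi factor $L$ centralizes $a$ and contains $G_\alpha$. Write $P_u$ for its unipotent radical, $P_u^-$ for the opposite radical, and $\sigma$ for the sum of the positive roots other than $\alpha$.

The group $N_x$ attached to the sequence $(xa^n)$ depends only on $xP$. So $b(x,p)=b_{N_x}(x,xp)$ is a cocycle on $X\times P$, which vanishes for $p\in P\cap K$. Its mean $\chi(p)$ is a homomorphism $P\to\RR$, and we regard $\chi$ also as a linear form on $Y\otimes\RR$. By \eqref{bd} and Lemma \ref{stable},
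\begin{equation}\label{sub}
\chi\le h,\qquad\chi(\mu)=h(\mu),\qquad\chi(\alpha^\vee)=0.
\end{equation}

\begin{lemma}\label{tail2}
There is a $(P\cap K)$-invariant function $\psi\in L^2_0(X)$ such that
\begin{equation}\label{psi2}
b(x,p)=\chi(p)+\psi(xp)-\psi(x)
\end{equation}
for almost all $x$ and all $p\in P$. If $\theta>0$ and $\theta\kappa(\mu)<1$, then $q^{\theta\psi}$ is integrable.
\end{lemma}

\begin{proof}
The operator in \eqref{temp} commutes with $a$, and has norm less than one for large $n$. Using it in place of $B$, the proof of Lemma \ref{cob} gives $\psi\in L^2_0(X)$ satisfying \eqref{psi2} for $p=a$. The difference $e$ between the two sides is a cocycle with mean zero, and $e(x,p)=e(xa^n,a^{-n}pa^n)$. For $p\in L$, ergodicity of $a$ shows that $e(\cdot,p)=0$. For $p\in P_u$ we have $a^{-n}pa^n\to1$, so $\|e(\cdot,p)\|_2=0$ by continuity of translation. In particular $\psi$ is $(P\cap K)$-invariant. Since $P/(P\cap K)$ is countable, one null set serves for all $p$.

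Let $\mu'=\alpha^\vee-j\mu$, where $j$ is so large that all roots of $P_u$ are negative on $\mu'$. Put $g_n=t_{\mu'}^n$. For $k\in P\cap K$, \eqref{psi2}, \eqref{sub} and \eqref{bd} give
\begin{equation}\label{step}
\psi(x)\le\psi(xkg_n)-nj\,h(\mu)+d(x,xkg_n).
\end{equation}
We average this over $k$. The group $K_\alpha$ lies in $P\cap K$, fixes $\psi$ and commutes with $a$. So by \eqref{temp} the first term averages to a function of norm at most $(2n+1)q^{-n}\|\psi\|_2$.

Let $I$ be the first congruence subgroup of $P_u^-\cap K$. Then $g_n^{-1}Ig_n\subset K$. The last term of \eqref{step} therefore has the same average over $P\cap K$ as over the open subgroup $(P\cap K)I$ of $K$. This subgroup has finitely many orbits on $X$. By the subadditive ergodic theorem, the average is $nh(\mu')+o(n)$, uniformly in $x$.

Finally, $h(\mu')-jh(\mu)\to2\kappa(\mu)$ as $j\to\infty$. Given $\varepsilon>0$, fix $j$ sufficiently large. Chebyshev's inequality then shows that the set where $\psi>2n(\kappa(\mu)+\varepsilon)$ has measure $O(n^2q^{-2n})$. The integrability follows.
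\end{proof}

In type $\widetilde A_2$ the triangle inequality supplied exactly the exponent we needed. Here we obtain it by choosing $\mu$ so that $\kappa(\mu)$ is nearly minimal.

\begin{lemma}\label{convex}
Let $0<s<1$. There are a generic dominant $\mu\in Y$ and a number $\theta>0$ such that $\theta\kappa(\mu)<1$ and $\theta\chi\ge s\sigma$ on the dominant cone.
\end{lemma}

\begin{proof}
Let $\kappa_0$ be the infimum of $\kappa$ over all generic points of $Y\otimes\RR$. The function $\kappa$ is upper semicontinuous, Weyl invariant, and unchanged by positive scaling. So the infimum can be approached by dominant points of $Y$. Put
$$h'=h-\kappa_0\sum_{\alpha'>0}|\alpha'|.$$

We claim that $h'$ is convex. By continuity it is enough to check this along lines which cross the walls transversally at generic points. Between walls, $h'-h$ is linear. At a crossing $\mu\in\ker\alpha$, the norm $h$ has a subgradient $\phi$ with $\phi(\alpha^\vee)=2\kappa(\mu)$. Its reflection $\phi-2\kappa(\mu)\alpha$ is another subgradient. So the slope of $h$ in the direction $u$ of the line jumps by at least $2\kappa_0|\alpha(u)|$. This is exactly the jump of the subtracted term, which proves the claim.

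Now let $\mu\in Y$ be generic and dominant, and put $\chi'=\chi-\kappa_0\sigma$. Then $\chi'(\alpha^\vee)=0$ and $\chi'(\mu)=h'(\mu)$. Let $u$ be near $\mu$, and let $u_0\in\ker\alpha$ be the midpoint of $u$ and its reflection. By convexity, symmetry and \eqref{sub},
$$h'(u)\ge h'(u_0)=h(u_0)-\kappa_0\sigma(u_0)\ge\chi'(u_0)=\chi'(u).$$
By convexity, $h'\ge\chi'$ everywhere. Evaluating at the reflections of $\mu$ in the other simple roots shows that $\chi'$ is nonnegative on every simple coroot. A nonzero dominant vector is a combination of the simple coroots with strictly positive coefficients. Hence $\chi\ge\kappa_0\sigma$ on the dominant cone.

If $\kappa_0>0$, choose $\mu$ with $\kappa(\mu)<\kappa_0/s$ and take $\theta=s/\kappa_0$. If $\kappa_0=0$, then $\chi$ is nonnegative on the simple coroots, and by \eqref{sub} it has norm one with respect to $h$. By compactness, $\chi\ge c\sigma$ on the dominant cone, for some $c>0$ independent of $\mu$. Choose $\mu$ with $\kappa(\mu)<c$ and take $\theta=1/c$.
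\end{proof}

Fix $s$, and take $\mu$ and $\theta$ as in Lemma \ref{convex}. Restricting $\psi$ to $K$, regard it as a function on $G/P=K/(P\cap K)$. Let $\nu$ be the $K$-invariant probability measure on $G/P$, and let $m$ be the probability measure proportional to $q^{\theta\psi}\nu$.

For $\lambda\in\Lambda_o$ and $\xi=kP$ with $k\in K$, write $\lambda k=k'p$ with $k'\in K$ and $p\in P$. Let $c(\lambda,\xi)$ be the class of $p$ in $Y/\ZZ\alpha^\vee$. By \eqref{short}, $b(k',p)=0$, so \eqref{psi2} gives $\psi(\lambda\xi)=\psi(\xi)+\chi(c(\lambda,\xi))$. The Jacobian of $\lambda$ at $\xi$ with respect to $\nu$ is $q^{-\sigma(c(\lambda,\xi))}$. Therefore
\begin{equation}\label{jac}
m(\lambda E)=\int_Eq^{(\theta\chi-\sigma)(c(\lambda,\xi))}\,dm(\xi)
\end{equation}
for every measurable set $E$.

Embed $G/P$ equivariantly in a projective space $\mathbf P^{r-2}$ which it spans. Hyperplane sections are null, so almost every $r$-tuple in $G/P$ is a projective frame. Choose a compact set $Z$ of such frames with $m^r(Z)>1/2$. The group $G$ acts properly on frames, so the translates $\lambda Z$ have bounded overlap. Since $m\ll\nu$, there is also a compact set $C\subset P_u^-$ such that $m(kCP)\ge1-1/(4r)$ for every $k\in K$.

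Write $\lambda=k_1t_{\mu_\lambda}k_2$, with $k_1,k_2\in K$ and $\mu_\lambda$ dominant. The sets $t_{\mu_\lambda}Ct_{\mu_\lambda}^{-1}$ are uniformly bounded, so $c(\lambda,\xi)=\mu_\lambda+O(1)$ for $\xi\in k_2^{-1}CP$. The set $Z_\lambda=Z\cap(k_2^{-1}CP)^r$ has measure at least $1/4$. By \eqref{jac} and Lemma \ref{convex},
$$m^r(\lambda Z_\lambda)\ge c'\,q^{-r(1-s)\sigma(\mu_\lambda)},$$
where $c'>0$ does not depend on $\lambda$. By bounded overlap, the right side is summable over $\Lambda_o$.

The integer $r$ and the form $\sigma$ depend only on the simple root $\alpha$, and $s$ may be taken arbitrarily close to $1$. Hence
$$\sum_{\lambda\in\Lambda_o}e^{-\varepsilon\dist(o,\lambda o)}<\infty\qquad\text{for every }\varepsilon>0.$$
So $\Lambda_o$ contains no nonabelian free group. By Lemma \ref{free}, $\Lambda$ is finite. This proves Theorem \ref{split}. \qed

\begin{remark}
Let $\Gamma$ be as in either theorem, and let $\rho$ be a homomorphism from $\Gamma$ to a totally disconnected locally compact group. The preimage of a compact open subgroup is commensurated. So either $\rho(\Gamma)$ is relatively compact, or $\rho$ has finite kernel and discrete image.
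\end{remark}

\begin{remark}
The argument needs the exact exponents in Proposition \ref{gap} and in \eqref{temp}, since a smaller rate of decay would not allow $s$ to approach $1$. We have not treated lattices in products, exotic buildings of types $\widetilde C_2$ and $\widetilde G_2$, or non-split groups other than those with buildings of type $\widetilde A_2$.
\end{remark}

\end{document}
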